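# Shintani descent on the Fargues–Fontaine curve and the test function conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the twisted orbital integrals of the test functions that Scholze defined using deformation spaces of $p$-divisible groups. For $p>2$ this proves the Haines–Kottwitz test function conjecture, at arbitrarily deep level, for the PEL Shimura varieties he considered. It also proves the stable case of the Scholze–Shin conjecture. For every reductive group we obtain a formula for Frobenius traces on the cohomology of local shtuka spaces. For every quasi-split group we show that the Fargues–Scholze correspondence is compatible with unramified base change.

## 1. Results

Scholze [S] expressed Frobenius–Hecke traces on PEL Shimura varieties with bad reduction through twisted orbital integrals of functions $\phi_{\tau,h}$. The value $\phi_{\tau,h}(\delta)$ is the trace of $\tau\times h$ on the cohomology of the deformation tower of the $p$-divisible group attached to $\delta$. He left these integrals uncomputed. Haines–Kottwitz [H, Conj. 6.1.1] and Scholze–Shin [SS, §7] conjectured that the answer comes from the Bernstein center.

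### Notation

Let $F/\mathbb Q_p$ be finite, with residue field $\mathbb F_q$, and put $k=\overline{\mathbb F}_q$ and $C=\widehat{\overline F}$. Let $F_r$ be the unramified extension of degree $r$, $\breve F$ the completed maximal unramified extension, and $\sigma$ the Frobenius. The map $\deg:W_F\to\mathbb Z$ sends geometric Frobenius to $1$.

Let $G/F$ be connected reductive. For $b\in G(\breve F)$, let $J_b\subset G(\breve F)$ be the centralizer of $b\sigma$. For $\delta\in G(F_r)$, put $N\delta=\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)\in J_\delta$. Put $\epsilon=(2\rho)(-1)\in Z(\hat G)$. If $\epsilon$ acts on a representation $V$ by a sign, call that sign $\epsilon_V$.

Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $\varphi_\pi$ be the semisimple parameter of $\pi$ constructed in [FS]. We normalize it so that, for tori, geometric Frobenius corresponds to a uniformizer.

An *excursion datum* $z$ consists of the following, for some open subgroup $W'\subset W_{F_r}$ of finite index:

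- finitely many algebraic representations $V_i$ of $\hat G\rtimes W'$;
- $\hat G$-maps $\alpha:1\to\bigotimes V_i$ and $\beta:\bigotimes V_i\to1$;
- elements $\tau_i\in W'$.

By [FS], it defines elements $z_F$ and $z_{F_r}$ of the Bernstein centers of $G(F)$ and $G(F_r)$. Each acts on an irreducible $\pi$ by $\beta\circ\bigotimes V_i(\varphi_\pi(\tau_i))\circ\alpha$. We write $z^{V,\tau}$ for the datum on $V^\vee\otimes V$ that gives $\operatorname{tr}V(\varphi_\pi(\tau))$.

Let $\mathcal G$ be a smooth affine $\mathcal O_F$-model of $G$ with connected fibers. Give $\mathcal G(\mathcal O_F)$ and $\mathcal G(\mathcal O_{F_r})$ volume one. Throughout, $h$ is a locally constant class function on $\mathcal G(\mathcal O_F)$. Its *Shintani lift* $\tilde h$ to $\mathcal G(\mathcal O_{F_r})$ is defined, using Lang's theorem, by
$$\tilde h(y^{-1}\sigma(y))=h(\sigma^r(y)y^{-1}),\qquad y\in\mathcal G(\mathcal O_{\breve F}).$$

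Suppose $G$ is quasi-split. Functions $\phi\in C_c^\infty(G(F_r))$ and $f\in C_c^\infty(G(F))$ *match* if, for every strongly regular $\gamma\in G(F)$,
$$\sum_{N\delta\sim\gamma}TO_{\delta\sigma}(\phi)=\sum_{\gamma'\sim\gamma}O_{\gamma'}(f).$$
The sums run over $\sigma$-conjugacy classes and conjugacy classes, and $\sim$ is conjugacy over $\overline F$.

### Main theorems

**Theorem A.** *Let $p>2$. Take any EL or PEL datum of [S, §3], with group $\mathcal G/\mathbb Z_p$, reflex field $E$, and cocharacter $\mu$ normalized as in [SS]. Let $\tau\in W_E$ have degree $r>0$. Put $d=\langle2\rho,\mu\rangle$ and $z=p^{rd/2}z^{V_{-\mu},\tau}$, where $V_{-\mu}$ has extreme weight $-\mu$.*

1. *For every $\delta\in G(\mathbb Q_{p^r})$ with semisimple norm,*
$$TO_{\delta\sigma}(\phi_{\tau,h})=TO_{\delta\sigma}(z_{\mathbb Q_{p^r}}*\tilde h).$$
2. *The functions $\phi_{\tau,h}$ and $z_{\mathbb Q_p}*h$ match.*

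Averaging an arbitrary $h$ under conjugation does not change $\phi_{\tau,h}$, so class functions suffice. Part 2 is the Scholze–Shin conjecture for the principal endoscopic group.

**Corollary.** *Take a Shimura variety as in [S, Thm. 5.7], with $p>2$. Let $\mathcal G'$ be a smooth affine model with connected fibers and $\mathcal G'(\mathbb Z_p)\subset\mathcal G(\mathbb Z_p)$, for instance any principal congruence model. Write $e_K$ for the idempotent of $K$. In the notation of that theorem,*
$$\operatorname{tr}(\tau\times e_{\mathcal G'(\mathbb Z_p)}f^p\mid H^*_{\mathrm{Sh},\xi})=\sum_{\alpha(\gamma_0;\gamma,\delta)=1}c(\gamma_0;\gamma,\delta)\,O_\gamma(f^p)\,TO_{\delta\sigma}(z_{\mathbb Q_{p^r}}*e_{\mathcal G'(\mathbb Z_{p^r})})\operatorname{tr}\xi(\gamma_0).$$

Averaging over the inertia coset of $\tau$ gives the Haines–Kottwitz formula for the semisimple trace.

Now let $G$ be arbitrary. Choose a normal open pro-$p$ subgroup $K\subset\mathcal G(\mathcal O_F)$ under which $h$ is invariant. Let $P_b$ be the stalk at $b$ of $T_V(j_!C_c(G(F)/K))$, where $T_V$ is the Hecke operator and $j$ is the inclusion of the trivial stratum of $\mathrm{Bun}_G$. Thus $P_b$ is the compactly supported cohomology of the level $K$ local shtuka space, with coefficients in the Satake sheaf $\mathcal S_V$. It is a compact complex of $J_b$-representations [FS, §IX.3]. An endomorphism $u$ therefore has a Hattori–Stallings trace $\mathrm{cl}(P_b,u)$ in the cocenter of $J_b$.

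**Theorem B.** *Let $V$ be a representation of $\hat G\rtimes W'$ on which $\epsilon$ acts by a sign, and let $\tau\in W'$ have degree $r>0$. Let $\ell$ be large, as in §2, and put $h^\vee(g)=h(g^{-1})$. For $\delta\in G(F_r)$ with semisimple norm,*
$$O_{N\delta}\big(\mathrm{cl}(P_\delta,\tau^{-1}\times h^\vee)\big)=\epsilon_V\,TO_{\delta\sigma}\big(z_{F_r}^{V,\tau^{-1}}*\tilde h\big).$$
*The orbital integral of $\mathrm{cl}(P_b,\tau^{-1}\times h^\vee)$ at a semisimple $\gamma\in J_b$ vanishes unless $(b\sigma,\gamma)$ is conjugate to some $(\delta\sigma,N\delta)$.*

**Theorem C.** *Let $G$ be quasi-split, with $p$ and $r$ arbitrary.*

1. *Let $\Theta$ be a stable virtual character of $G(F)$, and let $\tilde\Theta$ be a virtual $\sigma$-twisted character of $G(F_r)$. Suppose that $\tilde\Theta(\delta)=\Theta(N\delta)$ whenever $N\delta$ is strongly regular. Then, for each semisimple parameter $\psi$ over $F_r$, the same identity holds between the part of $\tilde\Theta$ with parameter $\psi$ and the part of $\Theta$ whose parameters restrict to $\psi$.*
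2. *If $\phi$ and $f$ match, then $z_{F_r}*\phi$ and $z_F*f$ match, for every excursion datum $z$.*

Part 2 is the case of unramified base change in Haines's transfer conjecture for the stable Bernstein center [H, §6.2].

### Previous results and scope

At parahoric level, the test function conjecture for local models is a theorem of Haines–Richarz [HR], following Kottwitz, Haines–Ngô and Pappas–Zhu; see also [AGLR]. At arbitrary level, Scholze–Shin [SS] treated products of Weil restrictions of general linear groups, and Chi–Haines [CH] treated their inner forms. Bertoloni Meli–Youcis [BMY] studied the stable identity for unramified unitary groups. These results at arbitrary level use global automorphic arguments. Theorem A covers all of Scholze's unitary and symplectic similitude groups.

For general local shtuka spaces, [HKW] computes characters on elliptic elements without the Weil action.

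For general groups, base change of central functions was known for spherical Hecke algebras (Clozel, Labesse), for parahoric and depth zero principal series centers (Haines), and for further principal series blocks [Li]. For Fargues–Scholze parameters, Feng [Fe] treats base change of degree $\ell$ modulo $\ell$. Cotner–Feng [CF] treat tame supercuspidals and large prime degree.

We use Fargues–Scholze parameters throughout. We do not treat ramified base change, and we do not prove the Scholze–Shin conjecture for proper endoscopic groups. Theorem A(1) reduces the latter to the twisted endoscopic transfer of the explicit function $z*\tilde h$.

### Method

A bundle with commuting $\sigma$-linear and $\sigma^r$-linear automorphisms descends to the curve of $F$ and also to the curve of $F_r$. We show that this symmetry persists in the presence of Hecke modifications. It turns excursion operators for $F_r$ into traces of Hecke operators for $F$.

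Several earlier ideas are used. The symmetry without modifications is that of Shintani descent for finite groups and of Kottwitz's proof of base change for unit elements. Theorem 3.2 is a relative of the "$S=T$" theorems of V. Lafforgue and Xiao–Zhu, expressed through categorical traces as in [GKRV]. Section 4 uses the fixed-point analysis of [HKW] and a construction of Drinfeld and Lafforgue–Zhu [LZ]. The Čech argument in §7 follows [Fa].

## 2. Traces

**Coefficients.** We take $\ell$ prime to the pro-orders of all compact subgroups of $G(F_r)$ and of the groups $J_b$. This excludes finitely many primes. It is harmless in Theorems A and C, since the parameters [S2] and $\phi_{\tau,h}$ [S, Prop. 4.2] are independent of $\ell$.

Sheaves have coefficients in $\Lambda=\mathcal O/\ell^n$, where $\mathcal O\ni\sqrt q$ is the ring of integers of a large finite extension of $\mathbb Q_\ell$. To pass to characteristic zero, we take the inverse limit over $n$ of the groups $H^0$ below and tensor with $\overline{\mathbb Q}_\ell$, keeping the same notation.

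**Kernels.** We use the six operations on v-stacks and the associated 2-category of kernels [HM]. Given $s,t:Y\to X$ and a sheaf $\mathcal F$ on $Y$, the kernel $T=t_!(\mathcal F\otimes s^*-)$ has trace
$$\operatorname{Tr}(T)=R\Gamma_c(\mathrm{Fix},\mathcal F),\qquad \mathrm{Fix}=\{(y,\ t(y)\xrightarrow{\sim}s(y))\}.$$
There is a cyclicity isomorphism $\operatorname{Tr}(T'T)\cong\operatorname{Tr}(TT')$.

Let $\theta,\theta'$ be automorphisms of $X,X'$, acting by pushforward. Let $\Phi:X\to X'$ be a kernel with right adjoint $\Phi^R$, and let $u:\Phi\theta\to\theta'\Phi$. Define $\operatorname{Tr}(\Phi,u)$ as the composite
$$\operatorname{Tr}(\theta)\to\operatorname{Tr}(\Phi^R\Phi\theta)\xrightarrow{u}\operatorname{Tr}(\Phi^R\theta'\Phi)\cong\operatorname{Tr}(\theta'\Phi\Phi^R)\to\operatorname{Tr}(\theta').\tag{2.1}$$
This construction respects composition. When $X$ is a point, $\Phi$ is an object $P$, and the image of $1$ is denoted $\mathrm{cl}(P,u)$.

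Two cases of (2.1) are geometric.

**(T1)** For $\Phi=s^*$ with $s$ proper, it is pullback between the fixed stacks.

**(T2)** Let $\Phi=t_!(\mathcal F\otimes-)$, with $t$ representable and $\mathcal F$ universally locally acyclic over the target. Let $\bar t$ be the map of fixed stacks. Then (2.1) comes from a map of sheaves $\bar t_!\Lambda\to\Lambda$. Its stalk is (2.1) for $R\Gamma_c(\mathcal F\otimes-)$ on the corresponding fiber of $t$, with the induced automorphism. In other words, it is given by Lefschetz–Verdier local terms. For $t$ étale and $\mathcal F=\Lambda$, it is the usual pushforward.

In (T1), the unit and counit are pullback maps. In (T2), they are defined relative to the target and commute with base change [FS, Thm. IV.2.23]. Pulling them back to the fixed stack of the target gives the assertion.

If a unimodular $p$-adic group $J$ acts on a locally profinite set $Y$, a Haar measure identifies $H_c^0([Y/J])$ with $C_c^\infty(Y)_J$. Restriction to a closed orbit is the orbital integral. For $X=[*/J]$, the class $\mathrm{cl}$ is the Hattori–Stallings trace. In particular, right convolution by $f$ on $C_c(J/K)$ has class $[f]$. The same holds for twisted traces.

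**Sheaves on $\mathrm{Bun}_G$.** Write $\iota_b:[*/J_b]\to\mathrm{Bun}_G$. We use the following results.

**(F1)** The category of sheaves on $\mathrm{Bun}_G$ is compactly generated, is unchanged by base change to $C$, and satisfies the Künneth formula. An object is compact exactly when its stalks $\iota_b^*$ are compact and almost all zero [FS, V.2.3, V.4.1, VII.7.10]. Consequently, kernels between such stacks and the $[*/J_b]$ are the same as colimit-preserving functors. The left adjoint kernels are those that preserve compact objects.

**(F2)** The Hecke operators are monoidal and compatible with fusion. The Hecke kernel with legs in $(\operatorname{Spd}C)^I$ is equivariantly pulled back from a kernel over the point with an action of $(W')^I$. This is [FS, Cor. IX.2.3], applied to $G\times G$ and the kernel of the identity. The commutativity constraint of $\operatorname{Rep}\hat G$ differs from the geometric one by $-1$ exactly when both factors are odd [FS, §VI.9].

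## 3. Shintani descent

For a perfectoid space $S/k$, the Fargues–Fontaine curves of $F$ and $F_r$ are quotients $Y_S/\sigma$ and $Y_S/\sigma^r$ of the same space. Thus $\mathrm{Bun}=\mathrm{Bun}_G$ classifies $G$-bundles $\mathcal E$ on $Y_S$ with a $\sigma$-linear automorphism $B$. The stack $\mathrm{Bun}_r$ for $G_{F_r}$ classifies bundles with a $\sigma^r$-linear automorphism $A$.

Pullback by $\sigma$ is an automorphism $\theta$ of $\mathrm{Bun}_r$. Its fixed stack classifies triples $(\mathcal E,A,B)$ with $AB=BA$. The inertia stack $\mathcal L$ of $\mathrm{Bun}$ classifies triples $(\mathcal E,B,g)$, where $g$ is linear and commutes with $B$. The substitution
$$g=A^{-1}B^r\tag{3.1}$$
identifies these two stacks. Put $H=H_c^0(\mathcal L)$.

For basic $b$, the stack $[J_b/J_b]$ is open in $\mathcal L$. So $f\in C_c^\infty(J_b)$ has a class $[f]\in H$.

The locus where $(\mathcal E,A)$ is trivial is the open substack $[G(F_r)/_\sigma G(F_r)]$. On it, $B=\delta\sigma$ and $g=N\delta$. So $\phi\in C_c^\infty(G(F_r))$ has a class $[\phi]_\sigma\in H$.

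Let $\mathsf t:H\to H$ be pullback along the automorphism $(\mathcal E,B,g)\mapsto(\mathcal E,gB,g)$.

**Lemma 3.1.** *We have $[\tilde h]_\sigma=[h]$, and $\mathsf t^m[h]=[h]$ for some $m\ge1$.*

*Proof.* Put $K_1=\mathcal G(\mathcal O_F)$ and $K_r=\mathcal G(\mathcal O_{F_r})$. Consider the profinite set of $y\in\mathcal G(\mathcal O_{\breve F})$ with $y^{-1}\sigma(y)\in K_r$. By Lang's theorem, it is a $K_1$-torsor over $K_r$ via $y^{-1}\sigma(y)$, and a $K_r$-torsor over $K_1$ via $\sigma^r(y)y^{-1}$. Hence
$$[K_r/_\sigma K_r]\cong[K_1/K_1]$$
over $\mathcal L$, and $\tilde h$ corresponds to $h$. On this stack $H_c^0=H^0$, by the choice of $\ell$. Both classes are therefore the pushforward of one function along one étale map.

Taking $r=1$ shows that $\mathsf t[h]$ is the class of the degree one lift of $h$. That lift is induced by a permutation of the conjugacy classes of a finite congruence quotient, so it has finite order on $h$. ∎

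For $V\in\operatorname{Rep}\hat G$, put $H(V)=H^0\operatorname{Tr}(T_V)$, so that $H(1)=H$. Cyclicity, followed by the commutativity constraint, gives an automorphism
$$s_V:H(V'\otimes V)\to H(V\otimes V')\to H(V'\otimes V).$$

Let $z$ be an excursion datum and put $V=\bigotimes_{i\in I}V_i$. By linearity, assume that $\epsilon$ acts on each $V_i$ by a sign and trivially on $V$. The group $(W')^I$ acts on $H(V)$; we let $\tau_i$ act through the $i$th factor. Put $R_i=\epsilon_{V_i}s_{V_i}$. For $n\in\mathbb Z$ define
$$z(n)=\beta\circ\prod_i\big(\tau_iR_i^{\,n\deg(\tau_i)/r}\big)\circ\alpha\ \in\operatorname{End}(H).$$

**Theorem 3.2.** *The $R_i$ commute with each other and with $(W')^I$. Moreover:*

- *(a) $z(0)[f]=[z_F*f]$;*
- *(b) $z(-1)[\phi]_\sigma=[z_{F_r}*\phi]_\sigma$;*
- *(c) $z(rn)=\mathsf t^nz(0)\mathsf t^{-n}$;*
- *(d) if $z=z^{V_1,\tau^{-1}}$ with $\deg\tau=r$, then $z(-1)=\epsilon_{V_1}\operatorname{Tr}(T_{V_1},\tau^{-1})$.*

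*Proof.* Part (a) is the definition of excursion operators, after taking traces.

*Step 1: constant sheaves.* Put $Q=(\operatorname{Spd}C)^I$. Let $\mathcal X\to Q$ be the fixed stack of the Hecke correspondence on $\mathrm{Bun}$. Let $\mathcal X_r\to Q$ be the fixed stack of the Hecke correspondence on $\mathrm{Bun}_r$ followed by $\theta$. Both carry the Satake sheaf of $\boxtimes V_i$.

By (F2), the degree zero compactly supported direct images on $Q$ are constant sheaves. Their values are $H(V)$ and $H_r(V)=H^0\operatorname{Tr}(\theta T_V)$. Their equivariant structures give the two actions of $(W')^I$. The operator $z_{F_r}$ acts on $H_r(1)=H$ by $\beta\circ(\tau_i)\circ\alpha$, computed in $H_r(V)$.

*Step 2: two connected open sets.* A point of $Q(S)$ gives degree one divisors $y_i$ on $Y_S$. Let $Q^\circ$ be the open set where $y_i\ne\sigma^{m*}y_j$ for all $m\ne0$. It contains the diagonal. Let $Q^{\circ\circ}\subset Q^\circ$ be the open set where the $y_i$ are also distinct. It is stable under $W_F^I$.

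Both sets are connected. Forgetting a coordinate is open and surjective, so by induction it suffices to treat its geometric fibers. Write $C^\flat$ as the completed algebraic closure of $L=k((\varpi^{1/p^\infty}))$, the tilt of the Lubin–Tate extension of $\breve F$. A fiber over $\operatorname{Spa}C'$ is an inverse limit over finite Galois extensions $L'/L$. Each term is the punctured open disc $\operatorname{Spa}C'\times\operatorname{Spa}L'$ with a closed set of classical points removed, and so is connected. Hence the average of a locally constant real function on the fiber over any open normal subgroup of $\operatorname{Gal}_L$ is constant. These averages converge pointwise to the function, which is therefore constant.

*Step 3: $\mathcal X$ and $\mathcal X_r$ agree over $Q^\circ$.* Over $Q^\circ$, the divisors $\Sigma_j=\sigma^{j*}(\sum_i y_i)$, for $j\in\mathbb Z$, are disjoint and locally finite. By Beauville–Laszlo gluing, a bundle on $Y_S$ amounts to a bundle $\mathcal E$ up to modification along these divisors, together with a lattice $\Xi_j$ along each $\Sigma_j$.

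Let $\mathcal Y$ classify tuples $(\mathcal E,B,g,\Xi)$. Here $\mathcal E$ is a bundle up to such modifications, $B$ and $g$ are commuting $\sigma$-linear and linear automorphisms, and $\Xi$ is a lattice along $\Sigma_0$ only.

A point of $\mathcal X$ is a bundle $\mathcal E_0$ preserved by $B$, with the modification $\mathcal E_0\dashrightarrow g^{-1}\mathcal E_0$. It is determined by $\Xi=\Xi_0$, through $\Xi_j=B^j\Xi$. Thus $\mathcal X|_{Q^\circ}\cong\mathcal Y$.

A point of $\mathcal X_r$ is a bundle $\mathcal E_0$ preserved by $A=g^{-1}B^r$, with the modification $\mathcal E_0\dashrightarrow B^{-1}\mathcal E_0$. This modification must be trivial along $\Sigma_j$ when $r\nmid j$. The conditions are therefore
$$\Xi_{j+r}=A\Xi_j\quad\text{for all }j,\qquad \Xi_{j+1}=B\Xi_j\quad\text{for }r\nmid j.$$
Given $\Xi_0=\Xi$, their unique solution is
$$\Xi_j=B^jg^{-\lceil j/r\rceil}\Xi.$$
Thus $\mathcal X_r|_{Q^\circ}\cong\mathcal Y$ as well.

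In both cases, the modification along $\Sigma_0$ is $\Xi\dashrightarrow g^{-1}\Xi$. So the maps to the local Hecke stack agree, and the Satake sheaves agree. By Step 2 we obtain $H_r(V)\cong H(V)$. Restricting to the diagonal shows that this isomorphism commutes with $\alpha$ and $\beta$, and that for $V=1$ it is induced by (3.1).

In the same way, the automorphism $B\mapsto gB$ of $\mathcal Y$ extends $\mathsf t$ to $H(V)$, compatibly with $\alpha$ and $\beta$.

*Step 4: comparing the actions.* By Step 2, we may compare operators over $Q^{\circ\circ}$. There $\Xi$ is a collection of independent lattices $\Xi^{(i)}$ along the $y_i$.

An element $w\in W'$ of degree $e$ acts $k$-linearly on $C^\flat$ by $w\circ\mathrm{Frob}_q^{\,e}$. Acting on the $i$th factor of $Q$, it therefore moves $y_i$ to $\sigma^{e*}y_i$. For $m\in\mathbb Z$, lift it to $\mathcal Y$ by
$$\Xi^{(i)}\longmapsto B^eg^m\,\Xi^{(i)},$$
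leaving the other data unchanged. The operator $B^eg^m$ commutes with $g$, so it identifies the old and new modifications. We obtain an action of $(W'\times\mathbb Z)^I$ on the stack together with its Satake sheaf. Write $[w,m]_i$ for the pullback operators on $H(V)$.

On $\mathcal X$, the Weil action leaves $\mathcal E_0$ unchanged. It replaces the lattice of $\mathcal E_0$ at $y_i$ by its lattice at $\sigma^{e*}y_i$. Hence it is $[w,0]_i$. On $\mathcal X_r$, the same description uses $A^{e/r}=B^eg^{-e/r}$. Hence the Weil action on $H_r(V)$ is $[w,-e/r]_i$.

To compute $s_{V_i}$, factor the modification as $\mathcal E_0\dashrightarrow\mathcal E'\dashrightarrow g^{-1}\mathcal E_0$, with the first step at $y_i$. Cyclicity is pushforward along the map that replaces $\mathcal E_0$ by $\mathcal E'$. This map sends $\Xi^{(i)}$ to $g^{-1}\Xi^{(i)}$, so cyclicity with the geometric commutativity constraint is $[1,1]_i$. Since $V$ is even, the sign in (F2) is $\epsilon_{V_i}$. Therefore
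$$R_i=[1,1]_i.$$

This proves the commutation assertion and (b). Replacing $B$ by $gB$ gives $\mathsf t[w,m]_i\mathsf t^{-1}=[w,m+e]_i$, which proves (c).

In (d), we have $z(-1)=\epsilon_{V_1}\,\mathrm{ev}\circ s_{V_1}\circ\tau^{-1}\circ\mathrm{coev}$. Apart from the sign, this is (2.1) for the adjunction between $T_{V_1}$ and $T_{V_1^\vee}$. ∎

## 4. Stable orbital integrals

In §§4–5, the group $G$ is quasi-split. Let $\gamma\in G(F)$ be strongly regular, with centralizer $T$.

The conjugation invariants of $g$ are global functions on the curve. They define a map from $\mathcal L$ to the locally profinite set $(G/\!/G)(F)$. The fiber of $G\to G/\!/G$ through $\gamma$ is $G/T$. So the corresponding closed substack of $\mathcal L$ is
$$\mathcal L_\gamma=\mathrm{Bun}_T=\coprod_{B(T)}[*/T(F)].$$
Fix a Haar measure on $T(F)$. Define a functional $SO_\gamma$ on $H$ by restricting to $\mathcal L_\gamma$ and summing over its components. Then $SO_\gamma[f]$ and $SO_\gamma[\phi]_\sigma$ are the stable and the stable twisted orbital integrals.

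**Lemma 4.1.** *We have $SO_\gamma\circ\mathsf t=SO_\gamma$ and $SO_\gamma\circ\operatorname{Tr}(T_V,\mathrm{id})=\operatorname{tr}(\epsilon\mid V)\,SO_\gamma$.*

*Proof.* Translation by a $T$-bundle preserves the sum over components. On $\mathrm{Bun}_T$, the map $B\mapsto\gamma B$ is such a translation. This gives the first identity.

For the second, work over $C$. Write $T_V=t_!(\mathcal S_V\otimes s^*-)$ on a bounded Hecke stack, and apply (T1) and (T2). A modification commuting with $g$ preserves its invariants. Over $\mathcal L_\gamma$, such modifications are modifications of $T$-bundles. They form finitely many copies of $\mathrm{Bun}_T$, indexed by cocharacters $\lambda$, and each copy is the graph of a translation.

Trivialize a $T$-bundle along the leg. This identifies the fiber of $t$, with its sheaf and automorphism, with a bounded affine Grassmannian, its Satake sheaf, and the action of $\gamma$. The local term $m_\lambda$ at the fixed point $\lambda$ is therefore independent of the $T$-bundle. Hence
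$$SO_\gamma\circ\operatorname{Tr}(T_V,\mathrm{id})=\Big(\sum_\lambda m_\lambda\Big)SO_\gamma.$$
By the Lefschetz–Verdier formula, $\sum m_\lambda$ is the trace of $\gamma$ on the cohomology of the Satake sheaf. The connected group $L^+G$ acts trivially on this cohomology. So the trace is the Euler characteristic, which is $\operatorname{tr}(\epsilon\mid V)$. ∎

**Proposition 4.2.** *For $x\in H$, the function $n\mapsto SO_\gamma(z(n)x)$ is a polynomial.*

*Proof.* We work over $\overline{\mathbb Q}_\ell$ and follow the construction in [LZ]. Since $\operatorname{Rep}\hat G$ is semisimple, there is an algebraic $\hat G$-module $M$, possibly of infinite dimension, with $H(V)=(M\otimes V)^{\hat G}$.

The automorphism $s_V$ of $H(V'\otimes V)$ is natural in $V'$, so it comes from an equivariant automorphism of $M\otimes V$. These automorphisms are natural in $V$. Rotating two factors one at a time is the same as rotating them together, so $s_{V\otimes V'}=s_Vs_{V'}$. Their matrix coefficients therefore make $M$ an $\mathcal O(\hat G)$-module, in such a way that $s_V$ is the tautological element of $\mathcal O(\hat G)\otimes\operatorname{End}V$.

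By (2.1), $\operatorname{Tr}(T_V,\mathrm{id})$ is multiplication by the character of $V$. Let $\mathfrak m\subset\mathcal O(\hat G)^{\hat G}$ be the ideal of $\epsilon$. By Lemma 4.1, $SO_\gamma$ factors through
$$M^{\hat G}/\mathfrak mM^{\hat G}=(M/\mathfrak mM)^{\hat G}.$$
Modulo $\mathfrak m$, the characteristic polynomial of $s_{V_i}$ is $(X-\epsilon_{V_i})^{\dim V_i}$. By Cayley–Hamilton, the commuting operators $R_i$ are unipotent on $(M/\mathfrak mM)\otimes\bigotimes V_i$.

Finally, $z(n)x=\beta\big(\prod_iR_i^{\,n\deg(\tau_i)/r}y\big)$, where $y=(\tau_i)\alpha(x)$ does not depend on $n$. The proposition follows. ∎

**Corollary 4.3.** *For every excursion datum, $z_{F_r}*\tilde h$ and $z_F*h$ match.*

*Proof.* Choose $m$ as in Lemma 3.1. By Theorem 3.2(c) and Lemma 4.1,
$$SO_\gamma(z(rmn)[h])=SO_\gamma(z(0)[h])\qquad\text{for all }n\in\mathbb Z.$$
The polynomial in Proposition 4.2 is therefore constant. Compare its values at $-1$ and $0$, using $[h]=[\tilde h]_\sigma$ and Theorem 3.2(a),(b). ∎

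For reductive $\mathcal G$ and $h=1$, this is a purely local proof of the spherical base change fundamental lemma.

## 5. Proof of Theorem C

We use Hansen's theorem [Han, Thms. 1.1, 1.4]. It says that $z_F$ preserves the functions whose stable orbital integrals vanish, and that it commutes with stable transfer from $J_b$ to $G(F)$ for basic $b$.

*Step 1: elements compact modulo the center.* Let $\Omega\subset G(F_r)$ be the open set where $N\delta$ is strongly regular and compact modulo the center. Let $\mathcal L^c\subset\mathcal L$ be the open substack where $g$ has these two properties and $(\mathcal E,B)$ is semistable.

For such a $\gamma$, its valuation cocharacter $\nu_\gamma$ is central. On $\mathcal L_\gamma$, the Newton cocharacters satisfy $\nu_{gB}=\nu_\gamma+\nu_B$ and $\nu_A=r\nu_B-\nu_\gamma$. Hence $\mathcal L^c$ is stable under $B\mapsto g^{\pm1}B$, and it contains $[\Omega/_\sigma G(F_r)]$.

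On strongly regular loci, twisted or not, orbital integration identifies classes with locally constant compactly supported functions on the space of orbits. So for $\phi\in C_c^\infty(\Omega)$, each $\mathsf t^{-n}[\phi]_\sigma$ is a finite sum of classes $[f_b]$ with $b$ basic.

Let $f$ match $\phi$. By Lemma 4.1, this sum has the same stable orbital integrals as $f$. Theorem 3.2(c) and Hansen's theorem give
$$SO_\gamma(z(rn)[\phi]_\sigma)=SO_\gamma(z(0)\mathsf t^{-n}[\phi]_\sigma)=SO_\gamma[z_F*f]$$
for all $n$ and all strongly regular $\gamma$. The polynomial in Proposition 4.2 is again constant. Thus $z_{F_r}*\phi$ matches $z_F*f$.

Let $(\Theta,\tilde\Theta)$ be as in part 1. Write $z\Theta$ and $z\tilde\Theta$ for the virtual characters obtained by multiplying each constituent by its eigenvalue. Then $z\Theta$ is stable by Hansen's theorem. Local integrability of characters and the Weyl integration formulas show that $\tilde\Theta$ and $\Theta$ agree on matching functions. Applying this to $z_{F_r}*\phi$ and $z_F*f$ gives
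$$(z\tilde\Theta)(\delta)=(z\Theta)(N\delta)\qquad\text{for }\delta\in\Omega.\tag{5.1}$$

*Step 2: all strongly regular elements.* Let $P=MU$ be a standard parabolic subgroup over $F$. Let $\Theta_U$ and $\tilde\Theta_U$ be the characters of the normalized Jacquet modules. Casselman's theorem [Ca] says that $\Theta(\gamma)=\delta_P^{1/2}(\gamma)\Theta_U(\gamma)$ when the regular element $\gamma\in M(F)$ strictly contracts $U$. Its twisted form [Ro] gives the same formula for $\tilde\Theta(\delta)$, with factor $\delta_P^{1/2}(N\delta)$, when $\delta\in M(F_r)$ and $N\delta$ strictly contracts $U$.

Choose $a$ in the center of $M(F)$ that strictly contracts $U$. For $\delta\in M(F_r)$ with strongly $G$-regular norm, these formulas give
$$\tilde\Theta_U(a^n\delta)=\Theta_U(a^{rn}\gamma)\qquad\text{for }n\gg0,$$
where $\gamma\in M(F)$ is any norm of $\delta$ in $M$. Both sides are finite sums of exponentials in $n$, so they agree at $n=0$. The same argument shows that $\Theta_U$ is stable. Thus $(\Theta_U,\tilde\Theta_U)$ satisfies the hypothesis of part 1 for $M$, and (5.1) applies to it.

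Now let $\delta$ be any element with strongly regular norm. The parabolic subgroup contracted by $N\delta$, and its canonical Levi factor, are $\delta\sigma$-stable. After $\sigma$-conjugation they are standard over $F_r$. Since conjugate standard parabolics are equal, they are defined over $F$, and $\delta\in M(F_r)$. The norm of $\delta$ is compact modulo the center of $M$.

Parameters are compatible with parabolic induction [FS, Cor. IX.7.3], so $z$ commutes with taking Jacquet modules. Casselman's formulas and (5.1) for $M$ now give (5.1) at $\delta$.

Excursion data span an algebra that separates semisimple parameters [FS, §VIII.3]. Among the finitely many parameters that occur, we can therefore isolate $\psi$. This proves part 1.

*Step 3: functions.* We use three standard results of harmonic analysis.

- Every function on $G(F_r)$ has a matching function [La, §3.3].
- Every stable tempered virtual character $\Theta$ has a lift $\tilde\Theta$ as in part 1 [MW, Ch. XI].
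- Such $\Theta$ detect stable orbital integrals [Ar].

Let $\phi$ match $f$, and let $z_{F_r}*\phi$ match $f'$. By part 1,
$$\Theta(f')=(z\tilde\Theta)(\phi)=(z\Theta)(f)=\Theta(z_F*f).$$
So $f'$ and $z_F*f$ have the same stable orbital integrals. ∎

## 6. Proof of Theorem B

Theorem 3.2 computes a class on $\mathcal L$. To recover the classes of the stalks $P_b$, we must rule out contributions from other strata. This uses a contraction argument.

Let $J_b^+$ be the set of $\gamma\in J_b$ such that $\gamma^{-1}(b\sigma)^r$ is $G(\breve F)$-conjugate to $\sigma^r$. Frobenius conjugation maps on $G(\breve F)$ are open [S, Lemma 4.4]. Hence $J_b^+$ is open, and
$$[G(F_r)/_\sigma G(F_r)]=\coprod_{b\in B(G)}[J_b^+/J_b]\quad\text{inside }\mathcal L.\tag{6.1}$$
Indeed, the $b$-part of either side is the quotient of $\{y:y^{-1}b\sigma(y)\in G(F_r)\}$ by $J_b\times G(F_r)$. Write $[f]_b\in H$ for the class of $f\in C_c^\infty(J_b^+)$.

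**Proposition 6.1.** *The class $\operatorname{Tr}(\iota_{b'}^*)[f]_b$ is $[f]$ if $b'=b$, and is zero otherwise.*

We first recall some geometry from [FS, II.3.7, III.5.1, §V.3, proof of V.4.2].

- The automorphism group of $\mathcal E_b$ is $\tilde J_b=J_b\ltimes\mathcal U_b$. Via the exponential, $\mathcal U_b$ is the space $H^0$ attached to the negative slopes of the isocrystal $(\mathfrak g,\operatorname{Ad}(b)\sigma)$. The complex $R\Gamma_c(\mathcal U_{b,C},\Lambda)$ is free of rank one in an even degree.
- There is a representable cohomologically smooth chart $[\widetilde{\mathcal M}_b/J_b]\to\mathrm{Bun}$. Here $\widetilde{\mathcal M}_b$ is an iterated extension of the spaces $H^1$ attached to the positive slopes. Its origin maps to $\mathcal E_b$.
- Let $Z$ be $\mathcal U_b$ or $\widetilde{\mathcal M}_b$. Then $Z$ is partially proper, and $Z^\circ=Z\smallsetminus\{0\}$ is a spatial diamond. The origin fills in exactly one of the two ends of $Z^\circ\times\operatorname{Spa}L$, in the sense of [FS, §IV.5].

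For $\gamma\in J_b^+$, the eigenvalues of $\operatorname{Ad}\gamma$ on the slope $\lambda$ part have valuation $r\lambda$. Thus $\gamma$ is compact modulo the center of $J_b$, and it normalizes arbitrarily small open subgroups. Also, $\gamma$ contracts $\widetilde{\mathcal M}_{b,C}$ to the origin, and $\gamma^{-1}$ contracts $\mathcal U_{b,C}$ to the origin.

**Lemma 6.2.** *Let $Z$ be as above. Let $\gamma\in J_b$ contract $Z_C$ and normalize a compact subgroup $K$. There is a continuous proper $K$-invariant function $\|\cdot\|:|Z_C|\to[0,\infty)$, vanishing only at $0$, with the following properties.*

1. *$\|\gamma x\|<\|x\|$ for $x\ne0$.*
2. *For every complex pulled back from $Z$, its compactly supported cohomology on $\{0<\|x\|\le1\}$ and on $\{\|x\|\ge1\}$ vanishes.*

*Proof.* Let $\mathcal T$ be the space of rank one points of $Z^\circ$ equipped with a real absolute value defining the valuation. Topologize it by descent from an affinoid perfectoid cover. The group $\mathbb R_{>0}$ acts freely and properly on $\mathcal T$, with compact Hausdorff quotient. This principal bundle is trivial: choose a compactly supported continuous function $\ge0$ that is nonzero on each orbit, and take its barycenter on each orbit.

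Normalizing $|\varpi|=1/2$ maps $|Z^\circ\times\operatorname{Spa}L|$ to $\mathcal T$. A trivialization then gives a continuous proper function to $\mathbb R_{>0}$. Since the origin is one of the two ends, this function or its inverse extends by zero at the origin. Call the result $\|\cdot\|$.

For $L'/L$ finite, the geometric fibers of $Z^\circ\times\operatorname{Spa}L'\to Z^\circ$ are punctured discs. On each of them, $\|\cdot\|$ is a constant multiple of $(-\log|\varpi|)^{\pm1}$, with one fixed sign. Call a function with this property *radial*. Translates, sums, and maxima over $K$ of radial functions are radial. So we may assume that $\|\cdot\|$ is $K$-invariant.

By contraction, there is an $n$ with $\|\gamma^nx\|<1$ whenever $\|x\|=1$. Radiality then gives $\|\gamma^nx\|<\|x\|$ for all $x\ne0$. Replacing $\|x\|$ by $\sum_{i=0}^{n-1}\|\gamma^ix\|$ gives property 1.

For property 2, it suffices by taking colimits to treat $\{\|x\|\in I\}$, where $I$ is a half-open interval with compact closure in $(0,\infty)$. Over $L'$, the closure of this set is proper over both $Z^\circ$ and $\operatorname{Spa}L'$. Its fibers over $Z^\circ$ are half-open annuli, on which the complex is constant. Their compactly supported cohomology vanishes. So the extension by zero has zero direct image on $Z^\circ$, and hence zero cohomology on $Z^\circ\times\operatorname{Spa}L'$. Now take the colimit over $L'$. ∎

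**Lemma 6.3.** *Let $X$ be the quotient of a partially proper diamond over $C$ by a pro-$p$ group, and let $g$ be an automorphism of $X$. Let $D^\circ\subset D\subset X$, with $D^\circ$ open and $D$ closed and proper. Assume that one of the following holds:*

- *(i) $gD\subset D^\circ$, in which case put $P=\Lambda_D$;*
- *(ii) $D\subset gD^\circ$, in which case put $P=\Lambda_{D^\circ}$.*

*Assume that $\mathrm{Fix}(g)$ lies over $D^\circ$, and let $u:P\to g_!P$ be the natural map. Let $\pi:X\to X'$ be cohomologically smooth, with $\pi g\cong\pi$. If $\pi_!P$ is a left adjoint kernel, then*
$$\mathrm{cl}(\pi_!P,u)=\operatorname{Tr}(\pi_!)(1),\qquad\text{where }1\in H_c^0(\mathrm{Fix}(g)).$$

*Proof.* Define a kernel $P'$ from $X$ to the point by $P'=R\Gamma_c(D^\circ,-)$ in case (i), and $P'=R\Gamma_c(D,-)$ in case (ii). The kernel of $PP'$ is the constant sheaf on the product of $D$ and $D^\circ$. The diagonal of $X$ is proper, so restriction to it gives
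$$e:PP'\to\Delta_!\Lambda_{D^\circ}\to\Delta_!\Lambda=\mathrm{id}.$$
The complex $P'g_!P$ is $R\Gamma(gD,\Lambda)$ in case (i) and $R\Gamma(D,\Lambda)$ in case (ii). Let $\eta$ be its element $1$.

By construction, the composite $P\xrightarrow{\eta}PP'g_!P\xrightarrow{e}g_!P$ is $u$. The map $P'g_!P\cong\operatorname{Tr}(g_!PP')\xrightarrow{e}\operatorname{Tr}(g)$ is pullback to $\mathrm{Fix}(g)$, so it sends $\eta$ to $1$.

The adjunction $(\pi_!,\pi^!)$ transports $(e,\eta)$ to such a pair for $(\pi_!P,P'\pi^!)$. By (2.1) and the naturality of cyclicity, the resulting class is $\operatorname{Tr}(\pi_!)(1)$. On the other hand, the transported $e$ corresponds to a map $P'\pi^!\to(\pi_!P)^R$. This map carries the transported $\eta$ to the adjoint of $u$. So the same class equals $\mathrm{cl}(\pi_!P,u)$. ∎

*Proof of Proposition 6.1.* For $j\in J_b$, let $\chi(j)\in\Lambda^\times$ be the scalar by which $\operatorname{Ad}(j)^*$ acts on $R\Gamma_c(\mathcal U_{b,C},\Lambda)$. By linearity, we may take $f=\operatorname{vol}(K)^{-1}1_{K\gamma}$. Here $K$ is an open pro-$p$ subgroup normalized by $\gamma$, with $K\gamma\subset J_b^+$ and $\chi(K)=1$.

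Put $X=[\widetilde{\mathcal M}_{b,C}/K]$. Let $\pi:X\to\mathrm{Bun}_C$ be the chart, and let $g$ be induced by $\gamma$. Each element of $K\gamma$ is contracting, so it fixes only the origin. Thus $\mathrm{Fix}(g)=[K\gamma/K]$, which is étale over $\mathcal L$ by (6.1).

We compute $\operatorname{Tr}(\pi_!)(1)$ by (T2). The fiber of $\pi$ over $\mathcal E_b$ is $\tilde J_b/K$, a disjoint union of copies of $\mathcal U_b$. The local term at $\gamma'\in K\gamma$ is that of $\operatorname{Ad}\gamma'$ at the origin of $\mathcal U_{b,C}$.

Apply Lemma 6.2 to $\gamma'^{-1}$ acting on $\mathcal U_b$, and let $D^\circ\subset D$ be the open and closed unit balls. Then $R\Gamma_c(D^\circ,\Lambda)=R\Gamma_c(\mathcal U_{b,C},\Lambda)$. By Lemma 6.3(ii), the local term is $\chi(\gamma')=\chi(\gamma)$. Therefore
$$\operatorname{Tr}(\pi_!)(1)=\chi(\gamma)[f]_b.$$

Next apply Lemma 6.2 to $\gamma$ acting on $\widetilde{\mathcal M}_b$, and let $D^\circ\subset D\subset X$ be the unit balls. The restriction map
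$$\pi_!\Lambda_D\longrightarrow\mathcal P:=\pi_!\Lambda_{[0/K]}$$
is an isomorphism. Indeed, at a $k$-point $x$ of $\mathrm{Bun}$, the stalk of its fiber is the compactly supported cohomology of $\pi^*x_!\Lambda$ on $D\smallsetminus[0/K]$. This vanishes by Lemma 6.2.

The object $\mathcal P$ is supported on the stratum $b$, and
$$\iota_b^*\mathcal P=R\Gamma_c(\tilde J_b/K,\Lambda)=C_c(J_b/K)\otimes R\Gamma_c(\mathcal U_{b,C},\Lambda).$$
So $\mathcal P$ is compact. Lemma 6.3(i) gives $\mathrm{cl}(\mathcal P,u)=\chi(\gamma)[f]_b$.

On the displayed stalk, $u$ is pullback along
$$jn\longmapsto jn\gamma^{-1}=j\gamma^{-1}\cdot\operatorname{Ad}(\gamma)(n).$$
Its class is therefore $\chi(\gamma)[f]$. All other stalks are zero. Apply $\operatorname{Tr}(\iota_{b'}^*)$ and cancel the unit $\chi(\gamma)$. ∎

*Proof of Theorem B.* Right convolution by $h$ on $C_c(G(F)/K)$ has class $[h]$. On the cohomology of the tower it induces the left action of $h^\vee$. By Theorem 3.2(b),(d) and Lemma 3.1,
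$$\mathrm{cl}(P_b,\tau^{-1}\times h^\vee)=\operatorname{Tr}(\iota_b^*)\operatorname{Tr}(T_V,\tau^{-1})[h]=\epsilon_V\operatorname{Tr}(\iota_b^*)\big[z_{F_r}^{V,\tau^{-1}}*\tilde h\big]_\sigma.$$
Use (6.1) to write the last bracket as $\sum_b[f_b]_b$. The orbital integral of $f_\delta$ at $N\delta$ is the twisted orbital integral at $\delta$, because both are restriction to the same closed substack. By Proposition 6.1, the class above is $\epsilon_V[f_b]$, and $f_b$ is supported on $J_b^+$. This proves both assertions modulo every $\ell^n$, and hence in characteristic zero. ∎

This proof uses $\tilde h$ only through the identity $[\tilde h]_\sigma=[h]$.

## 7. Proof of Theorem A

Now $F=\mathbb Q_p$. Fix $\delta$ with semisimple norm $\gamma=N\delta$. Put $J=J_\delta$, and let $I$ be the centralizer of $\gamma$ in $J$. It equals the $\sigma$-centralizer of $\delta$ in $G(F_r)$.

Let $\mathfrak M$ be the Rapoport–Zink space with covariant Frobenius $p\delta\sigma$, as normalized in [S]. Let $X$ be its reduced scheme, and let $\mathcal M_K$ be its level $K$ generic fiber over $C$. By [SW, Cor. 24.3.5] and [FS, §IX.3], for $V=V_\mu$ we have
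$$P_\delta=R\Gamma_c(\mathcal M_K,\Lambda)[d](d/2),\qquad\epsilon_V=(-1)^d.\tag{7.1}$$
The label $V_\mu$, as opposed to its dual, is fixed by our normalization for tori; compare [S, Prop. 4.10].

If $\mathcal M_K$ is empty, then $\phi_{\tau,h}$ vanishes on the orbit of $\delta$, and Theorem B gives part 1. So assume it is nonempty.

**Lemma 7.1.** *Let $Z\subset X$ be closed and quasi-compact. The completion of $\mathfrak M$ along $Z$ is a completion of a scheme of finite type with smooth generic fiber. Its level covers come from finite étale covers of that generic fiber.*

*Proof.* An EL datum can be replaced by its quasi-EL datum [S, Prop. 3.14]. A PEL datum decomposes according to the factors of the fixed algebra of the involution on the center. Its tower is open and closed in the product of the towers for the factors, being cut out by equality of the multipliers. By Morita equivalence, we are reduced to a symplectic space over a $p$-adic field, or a hermitian space over a quadratic étale algebra over such a field.

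Choose a totally real field with one place above $p$ and the required completion there. In the hermitian case, also choose a CM extension with the required completion. Choose a global form with the given localization at $p$ and with the signatures prescribed by $\mu$. The only obstruction is a parity condition, which can be met at an auxiliary finite place.

The resulting group is quasi-split at $p$. By [KMS, Thm. 1], every admissible isocrystal occurs at a $k$-point of its PEL moduli space. (When $\mu$ is central, use any CM point.) For sufficiently small level away from $p$, Rapoport–Zink uniformization identifies the completion along $Z$, and its covers, with a completion of this moduli space and its level covers [RZ, Thm. 6.23], [Fa, §3.1]. ∎

By [S, Thm. 2.8], it follows that all the deformation spaces have controlled cohomology. Thus $\phi_{\tau,h}$ is always given by the trace in [S, Def. 4.1].

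Write $]Z[\ \subset\mathcal M_K$ for the open tube over $Z$. Let $\Psi$ be the nearby cycles of the direct image of $\Lambda$ from level $K$. By Lemma 7.1 and Berkovich's comparison theorem [Be, §3], $\Psi$ is constructible of finite Tor-dimension, and
$$R\Gamma(]Z[,\Lambda)=R\Gamma(Z,\Psi).\tag{7.2}$$
In particular, the stalks of $\Psi$ are the cohomology complexes of Scholze's deformation spaces.

The irreducible components of $X$ are projective and form a locally finite family. The group $J$ acts continuously on $\mathfrak M$. It has finitely many orbits on the components, with compact open stabilizers [RZ, Fa, Mi]. For a nonempty finite set $S$ of components with nonempty intersection $Z_S$, put
$$M_S=R\Gamma_c(]Z_S[,\Lambda)\otimes\det(\Lambda^S)[\,|S|-1\,].$$
This complex is perfect, by (7.2) and Poincaré duality.

The tubes of the components cover $\mathcal M_K$. The Čech resolution gives a finite equivariant filtration of $R\Gamma_c(\mathcal M_K,\Lambda)$ whose associated graded is
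$$\bigoplus_SM_S=\bigoplus_{S\bmod J}\text{c-Ind}_{J_S}^JM_S.$$
Each summand on the right is compact, by the choice of $\ell$.

Put $u=\tau^{-1}\times h^\vee$. By additivity, its class is represented by $\sum_{S\bmod J}f_S$. Here
$$f_S(j)=\operatorname{vol}(J_S)^{-1}\operatorname{tr}(j^{-1}u\mid M_S)$$
if $j\tau$ preserves $S$, and $f_S(j)=0$ otherwise. Unfolding the orbital integral gives the finite sum
$$O_\gamma\big(\mathrm{cl}(R\Gamma_c(\mathcal M_K,\Lambda),u)\big)=\sum_{S\in I\backslash\{S:\ \gamma\tau S=S\}}\operatorname{vol}(I_S)^{-1}\operatorname{tr}(\gamma^{-1}u\mid M_S).\tag{7.3}$$

Identify $X(k)$ with a set of Dieudonné lattices, and so with a subset of $G(\breve F)/\mathcal G(\mathcal O_{\breve F})$. Up to absolute Frobenius, $\gamma\tau$ acts on the special fiber by pullback along
$$\gamma^{-1}(\delta\sigma)^r=\sigma^r.$$
This is the Frobenius of the $\mathbb F_{p^r}$-structure defined by $\delta$. By Lang's theorem, its fixed points are the points of $X(k)$ lying in $G(F_r)/\mathcal G(\mathcal O_{F_r})$.

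At such a point $x$, the descended $p$-divisible group is the one attached to $x^{-1}\delta\sigma(x)$. The trace of $\gamma\tau\times h$ on $\Psi_x$ is therefore $\phi_{\tau,h}(x^{-1}\delta\sigma(x))$. For cosets $x$ outside $X(k)$, this value of $\phi_{\tau,h}$ is zero by definition.

Poincaré duality, (7.2), and the Grothendieck–Lefschetz formula on the projective scheme $Z_S$ give
$$\operatorname{tr}(\gamma^{-1}u\mid M_S)=(-1)^{|S|-1}\operatorname{sgn}(\gamma\tau\mid S)\,p^{-rd}\sum_{x\in Z_S(\mathbb F_{p^r})}\phi_{\tau,h}(x^{-1}\delta\sigma(x)).$$
Insert this in (7.3) and sum over $S$ first. For fixed $x$, the set $S$ runs over the invariant faces of the simplex spanned by the components through $x$. The signs add up to the Lefschetz number of an automorphism of a simplex, which is $1$. Hence (7.3) equals $p^{-rd}\,TO_{\delta\sigma}(\phi_{\tau,h})$.

The shift and twist in (7.1) multiply this by $(-1)^dp^{rd/2}$. Comparing with Theorem B gives
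$$TO_{\delta\sigma}(\phi_{\tau,h})=p^{rd/2}\,TO_{\delta\sigma}\big(z_{F_r}^{V_\mu,\tau^{-1}}*\tilde h\big).$$
Since $V_{-\mu}$ is dual to $V_\mu$, this is part 1. Part 2 follows from Corollary 4.3. ∎

*Proof of the Corollary.* Let $h$ be the conjugation average of $e_{\mathcal G'(\mathbb Z_p)}$. Lemma 3.1, applied to $\mathcal G'$, gives $[e_{\mathcal G'(\mathbb Z_{p^r})}]_\sigma=[h]$. So this idempotent can replace $\tilde h$ in Theorem B, and therefore in Theorem A(1). Substitute the result in [S, Thm. 5.7]. ∎

## References

- [AGLR] J. Anschütz, I. Gleason, J. Lourenço, T. Richarz, *On the p-adic theory of local models*, arXiv:2201.01234.
- [Ar] J. Arthur, *On local character relations*, Selecta Math. 2 (1996).
- [Be] V. Berkovich, *Vanishing cycles for formal schemes II*, Invent. Math. 125 (1996).
- [BMY] A. Bertoloni Meli, A. Youcis, *The Scholze–Shin conjecture for unramified unitary groups*, preprint, 2019.
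- [Ca] W. Casselman, *Characters and Jacquet modules*, Math. Ann. 230 (1977).
- [CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II*, arXiv:2609.16387.
- [CH] J. Chi, T. Haines, *On the cohomology of simple Shimura varieties with non quasi-split local groups*, arXiv:2501.12127.
- [Fa] L. Fargues, *Cohomologie des espaces de modules de groupes p-divisibles et correspondances de Langlands locales*, Astérisque 291 (2004).
- [Fe] T. Feng, *Modular functoriality in the local Langlands correspondence*, preprint.
- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
- [GKRV] D. Gaitsgory, D. Kazhdan, N. Rozenblyum, Y. Varshavsky, *A toy model for the Drinfeld–Lafforgue shtuka construction*, Indag. Math. 33 (2022).
- [H] T. Haines, *The stable Bernstein center and test functions for Shimura varieties*, arXiv:1304.6293.
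- [Han] D. Hansen, *Excursion operators and the stable Bernstein center*, 2026.
- [HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, arXiv:1709.06651.
- [HM] C. Heyer, L. Mann, *6-functor formalisms and smooth representations*, arXiv:2410.13038.
- [HR] T. Haines, T. Richarz, *The test function conjecture for parahoric local models*, arXiv:1801.07094.
- [KMS] M. Kisin, K. Madapusi Pera, S. W. Shin, *Honda–Tate theory for Shimura varieties*, Duke Math. J. 171 (2022).
- [La] J.-P. Labesse, *Cohomologie, stabilisation et changement de base*, Astérisque 257 (1999).
- [Li] S. Li, *Base change fundamental lemma for Bernstein centers of principal series blocks*, arXiv:2602.12336.
- [LZ] V. Lafforgue, X. Zhu, *Décomposition au-dessus des paramètres de Langlands elliptiques*, arXiv:1811.07976.
- [Mi] Y. Mieda, *On irreducible components of Rapoport–Zink spaces*, IMRN (2020).
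- [MW] C. Mœglin, J.-L. Waldspurger, *Stabilisation de la formule des traces tordue*, Birkhäuser, 2016.
- [Ro] J. Rogawski, *Trace Paley–Wiener theorem in the twisted case*, Trans. AMS 309 (1988).
- [RZ] M. Rapoport, T. Zink, *Period spaces for p-divisible groups*, Ann. of Math. Studies 141 (1996).
- [S] P. Scholze, *The Langlands–Kottwitz method and deformation spaces of p-divisible groups*, arXiv:1110.0230.
- [S2] P. Scholze, *Geometrization of the local Langlands correspondence, motivically*, arXiv:2501.07944.
- [SS] P. Scholze, S. W. Shin, *On the cohomology of compact unitary group Shimura varieties at ramified split places*, arXiv:1110.0232.
- [SW] P. Scholze, J. Weinstein, *Berkeley lectures on p-adic geometry*, Ann. of Math. Studies 207 (2020).
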